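\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sym}{\mathrm{Sym}_2}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}

\title{Smooth isometric immersions of flat $n$-tori into $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every flat $n$-torus has a smooth isometric immersion into $\R^{2n}$ and a smooth isometric embedding into $\R^{2n+2}$. By a theorem of Tompkins the dimension $2n$ is optimal. The problem is reduced to finding periodic solutions of the Monge--Amp\`ere system, which we assemble from two-dimensional blocks. The blocks come from a compactly supported form of the diagonalisation by symmetric gradients that Cao and Sz\'ekelyhidi introduced for the Monge--Amp\`ere equation.
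\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda\subset\R^n$ be a lattice, $n\geq2$. This note concerns the least dimension $q$ in which the flat torus $\R^n/\Lambda$ can be realised by a smooth solution of
\begin{equation}\label{e:iso}
(\nabla u)^T\nabla u=\Id,\qquad u:\R^n/\Lambda\to\R^q .
\end{equation}
When $\Lambda$ is rectangular, a product of $n$ plane circles solves \eqref{e:iso} with $q=2n$. Tompkins \cite{Tompkins} showed that one cannot do better: no closed flat $n$-manifold has a smooth isometric immersion into $\R^{2n-1}$. Products of circles also serve for the tori that cover a rectangular one, but these form a null set among all flat tori. The question is whether $q=2n$ suffices for every lattice.

For $n=2$ the answer is yes, by Pinkall's construction of Hopf tori \cite{Pinkall}. A recent preprint \cite{OpenAI} immerses every closed surface isometrically in $\R^4$. For $n\geq3$ the question has, to our knowledge, remained open, and the bounds we know of that hold for all flat tori are quadratic in $n$. A product of at most $n(n+1)/2$ circles gives $q=n(n+1)$. The refinements of Nash's theorem \cite{Nash56} by Gromov and G\"unther \cite{Gromov86,Gunther} give
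\[
q=\tfrac12n(n+1)+\max\{2n,n+5\};
\]
see \cite{Gromov17} for a survey of the problem of the least dimension. At low regularity much less room is needed. The Nash--Kuiper theorem \cite{Nash54,Kuiper} gives $C^1$ solutions with $q=n+1$, and $C^{1,\theta}$ isometric embeddings of general closed manifolds into $\R^{2n}$ are constructed in \cite{CSWhitney} for a range of small $\theta$.

What makes the smooth problem in $\R^{2n}$ delicate? For $n\geq4$ the system \eqref{e:iso} has more equations than unknowns, and Cartan's theory \cite{Cartan,Moore} leaves very little freedom in the second fundamental form of a solution. Nor can a product of plane curves be deformed in a straightforward way. At such a product, a normal variation changes only the diagonal entries of the metric. A tangential variation adds a symmetric gradient, which has mean zero. So the angles of the lattice cannot be changed to first order.

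We approach \eqref{e:iso} through the system
\begin{equation}\label{e:MA}
(\nabla v)^T\nabla v=A+\sym\nabla w,\qquad v:\R^n/\Lambda\to\R^k,\quad w:\R^n/\Lambda\to\R^n,
\end{equation}
where $A$ is a constant positive definite matrix. Up to normalisation, this is the first order form of the Monge--Amp\`ere system \cite{LP,Lewicka}. For variable $A$ on a domain, solutions of class $C^{1,\theta}$ for all $\theta<1$ are obtained in \cite{CHIL} when $k=n(n-1)/2+1$, and \cite{IL} transfers such flexibility results to isometric immersions. In the case $n=2$, $k=1$, Cao and Sz\'ekelyhidi \cite{CS} observed that the corrector $\sym\nabla w$ can be put to active use: by solving a linear first order system for $w$, one can make the deficit matrix diagonal. We take this idea from convex integration to the construction of exact smooth solutions, and obtain the following results.

\begin{theorem}\label{t:main}
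Every flat $n$-torus admits a $C^\infty$ isometric immersion into $\R^{2n}$ and a $C^\infty$ isometric embedding into $\R^{2n+2}$. The immersion can be chosen to be a finite cyclic covering of an embedded flat torus of arbitrarily small diameter.
\end{theorem}

\begin{theorem}\label{t:MA}
Let $\Lambda\subset\R^n$ be a lattice and let $A$ be a constant positive definite matrix. Then \eqref{e:MA} has a smooth solution if and only if $k\geq n$. In that case $\|v\|_0+\|w\|_0$ can be made arbitrarily small.
\end{theorem}

The proof has three ingredients. The first is a two-dimensional solution $(f,g)$ of \eqref{e:MA} with $A_{12}\neq0$, where $f$ is supported in a thin vertical strip and $g$ in a thin horizontal one. To construct it we diagonalise the linearised deficit by a corrector supported in the crossing of the strips. This is possible up to one scalar obstruction, which is the first order obstruction described above. We absorb it by tilting the rulings of $f$, and the tilt produces a non-zero $A_{12}$ at second order. As in \cite{Nash56}, the linearised equation is then solved algebraically and the nonlinear one by the Nash--Moser theorem.

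Secondly, we place one such block in each coordinate $2$-plane. Blocks that share a component of $v$ use disjoint strips, so they do not interact. Disjoint supports play a similar role in the Mikado flows of \cite{DS}. Thirdly, for flat metrics the passage from \eqref{e:MA} to \eqref{e:iso} can be made exact. This is a form of the classical device of taking the sum and difference of two maps, which relates isometric pairs to infinitesimal bendings \cite{Pogorelov} and short maps to monotone ones \cite{Minty}.

Two limitations should be stated. We obtain an \emph{embedding} into $\R^{2n}$ only for tori close to a cubical one, so for a general flat torus the least embedding dimension is one of $2n$, $2n+1$, $2n+2$, and we do not determine which. Also, the argument does not cover closed flat manifolds other than tori.

\section{Preliminaries}\label{s:prelim}

We write $\T^n=\R^n/\Z^n$, denote the $C^m$ norm by $\|\cdot\|_m$, and set
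\[
a\odot b=a\otimes b+b\otimes a,\qquad \sym\nabla w=\tfrac12(\nabla w+\nabla w^T),\qquad M:M'=\operatorname{tr}(M^TM').
\]
Symmetric matrices are identified with quadratic forms, so that $(\nabla v)^T\nabla v=|dv|^2$ and $\sym\nabla w=dy\cdot dw$ in coordinates $y$. The space of symmetric $2\times2$ matrices is $\Sym$.

In the plane we use coordinates $(s,t)$, and for a $\Sym$-valued field $E$ we put
\[
\cK(E)=\partial_s\partial_tE_{12}-\tfrac12\partial_t^2E_{11}-\tfrac12\partial_s^2E_{22}.
\]
Direct computation gives the standard identities
\begin{equation}\label{e:ident}
\cK(\nabla f\otimes\nabla f)=\det\nabla^2f,\qquad \cK(\sym\nabla w)=0,\qquad
\nabla f\odot\nabla\alpha=2\sym\nabla(\alpha\nabla f)-2\alpha\nabla^2f .
\end{equation}

\begin{lemma}\label{l:kernel}
If $E\in C^\infty(\T^2,\Sym)$ and $\cK(E)=0$, then $E=\int_{\T^2}E+\sym\nabla W$ for some $W\in C^\infty(\T^2,\R^2)$.
\end{lemma}

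\begin{proof}
For $\xi\in\Z^2\setminus\{0\}$ the hypothesis says that $\hat E(\xi)\xi^\perp\cdot\xi^\perp=0$. Hence $\hat E(\xi)=\xi\odot c(\xi)$ for a unique vector $c(\xi)$, and $|c(\xi)|\leq C|\hat E(\xi)|$. Take $\hat W(\xi)=c(\xi)/(\pi i)$.
\end{proof}

The next lemma allows us to work near a cubical lattice. Approximation by lattices with cyclic quotient goes back to Paz and Schnorr \cite{PS}; we include the short argument. Let $\Lambda^*$ be the group of linear forms that take integer values on $\Lambda$.

\begin{lemma}\label{l:lattice}
Let $\xi_1,\dots,\xi_n$ be a basis of $\Lambda^*$ and let $A$ be a positive definite form on $\R^n$. For every large integer $N$ there is a linear isomorphism $\ell=(\ell_1,\dots,\ell_n):\R^n\to\R^n$, with $\ell_j\in\Lambda^*$ and $|\ell|\leq CN$, such that
\begin{itemize}
\item[(i)] $A=\ell^TG_N\ell$, where $N^2G_N\to\Id$ as $N\to\infty$;
\item[(ii)] $\ell$ induces a finite cyclic covering $\pi:\R^n/\Lambda\to\T^n$, and the map $(\pi,\xi_1):\R^n/\Lambda\to\T^n\times\R/\Z$ is injective.
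\end{itemize}
\end{lemma}

\begin{proof}
The Gram--Schmidt process gives linear forms $\omega_j=\sum_{l\leq j}r_{jl}\xi_l$ with $A=\sum_j\omega_j^2$. With the convention $\xi_{n+1}=0$, set
\[
\ell_j=\sum_{l\leq j}\lfloor Nr_{jl}\rfloor\,\xi_l+\xi_{j+1}.
\]
Then $\ell_j/N\to\omega_j$. So $\ell$ is invertible for large $N$, it induces a finite covering $\pi$, and (i) holds. By induction on $j$, each $\xi_j$ is an integer combination of $\xi_1,\ell_1,\dots,\ell_{n-1}$. Thus these forms generate $\Lambda^*$, and $(\pi,\xi_1)$ is injective. In particular $\ker\pi$ is isomorphic to a finite subgroup of $\R/\Z$, hence cyclic.
\end{proof}

Let $Q=[-1,1]^2$, and let $C^\infty_Q$ be the space of smooth functions on $\R^2$ that vanish outside $Q$, graded by the norms $\|\cdot\|_m$. We use the terminology of Hamilton \cite{Hamilton}. The space $C^\infty_Q$ is tame. Indeed, regard $[-1,1]$ as an arc of a circle $S$. Subtracting from a function on $S$ the Seeley extension \cite{Seeley} of its restriction to the complementary closed arc defines a projection onto the functions supported in $[-1,1]$. Doing this in each variable gives a projection of $C^\infty(S\times S)$ onto $C^\infty_Q$ that is bounded in every $C^m$ norm, and a tame direct summand of a tame space is tame.

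Nonlinear differential operators with smooth coefficients, integration with respect to one variable, and compositions of such maps are smooth and tame, also when they depend smoothly on finitely many real parameters. We need the following form of the Nash--Moser theorem.

\begin{theorem}[{\cite[Theorem III.1.1.3]{Hamilton}}]\label{t:NM}
Let $\mathcal X,\mathcal Y$ be tame Fr\'echet spaces, $U\subset\mathcal X$ open, and $P:U\to\mathcal Y$ a smooth tame map. Suppose that there is a smooth tame map $V:U\times\mathcal Y\to\mathcal X$, linear in the second variable, with $DP(x)V(x,y)=y$. Then $P(U)$ contains a neighbourhood of $P(x)$ for every $x\in U$.
\end{theorem}

Finally, we fix once and for all a function $b\in C_c^\infty(-\frac12,\frac12)$ with $b\geq0$ and $\int b=1$.

\section{Diagonalisation}\label{s:diag}

In \cite{CS} a symmetric gradient is added to a matrix field so that it becomes a multiple of the identity. Here the target is the span of two matrix fields close to $e_1\otimes e_1$ and $e_2\otimes e_2$. This is one condition on the corrector instead of two. The remaining freedom lets us keep the corrector supported in $Q$, at the cost of one real parameter.

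\begin{proposition}\label{p:diag}
Let $G_0\in C^\infty_Q(\Sym)$ satisfy $\int_Q(G_0)_{12}\neq0$. There is $\sigma_1>0$ with the following property. Suppose that $H_1,H_2\in C^\infty(Q,\Sym)$ and $G\in C^\infty_Q(\Sym)$ satisfy
\begin{equation}\label{e:close}
\|H_1-e_1\otimes e_1\|_1+\|H_2-e_2\otimes e_2\|_1+\|G-G_0\|_0<\sigma_1 .
\end{equation}
Then for every $D\in C^\infty_Q(\Sym)$ there are $\Phi\in C^\infty_Q(\R^2)$, $d_1,d_2\in C^\infty_Q$ and $c\in\R$ such that
\begin{equation}\label{e:diag}
D+\sym\nabla\Phi+cG=d_1H_1+d_2H_2 .
\end{equation}
The map $(H_1,H_2,G,D)\mapsto(\Phi,d_1,d_2,c)$ is smooth, tame, and linear in $D$.
\end{proposition}

\begin{proof}
If $\sigma_1$ is small, the $2\times2$ matrix formed by the diagonal entries of $H_1$ and $H_2$ is close to the identity. Hence there is a unique field
\[
m=\begin{pmatrix}m_1&1\\1&m_2\end{pmatrix}\qquad\text{with}\qquad m:H_1=m:H_2=0 .
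\]
It satisfies $\|m_1\|_1+\|m_2\|_1\leq C\sigma_1$, and in particular it is invertible. A symmetric matrix is a combination of $H_1$ and $H_2$ exactly when it is orthogonal to $m$, and the coefficients are then found from its diagonal entries. It therefore suffices to solve
\[
m:\sym\nabla\Phi=h,\qquad\text{where}\quad h=-m:(D+cG)\in C^\infty_Q .
\]
Put $W=m\Phi$ and $\kappa=m^{-1}\dv m$, so that $\|\kappa\|_0\leq C\sigma_1$. The equation becomes
\begin{equation}\label{e:div}
\partial_sW_1+\partial_tW_2-\kappa_1W_1-\kappa_2W_2=h .
\end{equation}

We look for a solution with $W_2=b(s)z(t)$. Define
\begin{gather*}
\mu(s,t)=\exp\Big(-\int_{-1}^s\kappa_1(s',t)\,ds'\Big),\qquad B(t)=\int_{-1}^1\mu b\,ds,\\
\nu(t)=\exp\Big(-\int_{-1}^t\frac1{B(t')}\int_{-1}^1(\mu\kappa_2b)(s,t')\,ds\,dt'\Big),\qquad \omega=\frac{\mu\nu}{B}.
\end{gather*}
These four functions are equal to $1+O(\sigma_1)$ uniformly. Consequently
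\[
\int_Q\omega\,m:G=2\int_Q(G_0)_{12}+O(\sigma_1)\neq0
\]
for small $\sigma_1$, and we may choose
\[
c=-\frac{\int_Q\omega\,m:D}{\int_Q\omega\,m:G},\qquad\text{so that}\qquad\int_Q\omega h=0 .
\]
Now set
\begin{align*}
z(t)&=\frac1{\nu(t)}\int_{-1}^t\int_{-1}^1(\omega h)(s,t')\,ds\,dt',\\
W_1(s,t)&=\frac1{\mu(s,t)}\int_{-1}^s\big[\mu\,(h-bz'+\kappa_2bz)\big](s',t)\,ds' .
\end{align*}
Differentiating $\mu W_1$ in $s$ gives \eqref{e:div}.

It remains to check the supports. Since $\int_Q\omega h=0$ and $h\in C^\infty_Q$, the function $z$ vanishes to infinite order at $t=\pm1$. Thus $W_2$ and the integrand defining $W_1$ belong to $C^\infty_Q$. Differentiating $\nu z$ gives
\[
Bz'-z\int_{-1}^1\mu\kappa_2b\,ds=\int_{-1}^1\mu h\,ds .
\]
This says that the integrand defining $W_1$ has zero integral over $s\in[-1,1]$ for every $t$. Hence $W_1\in C^\infty_Q$, and $\Phi=m^{-1}W$ is the required corrector. All the formulas are linear in $D$ and are composed of the operations listed in Section \ref{s:prelim}, so they define a smooth tame map.
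\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:MA}}\label{s:proof}

Both theorems rest on the following two-dimensional statement, whose proof is given in Section \ref{s:block}.

\begin{proposition}[Block]\label{p:block}
For every $\delta\in(0,\frac12)$ there are $f,g\in C^\infty(\T^2)$, $W\in C^\infty(\T^2,\R^2)$ and a constant matrix $M\in\Sym$ with $M_{12}\neq0$ such that
\begin{gather}
\nabla f\otimes\nabla f+\nabla g\otimes\nabla g=M+\sym\nabla W,\label{e:block}\\
\operatorname{supp}f\subset\{\operatorname{dist}(s,\Z)\leq\delta\},\qquad
\operatorname{supp}g\subset\{\operatorname{dist}(t,\Z)\leq\delta\}.\label{e:supp}
\end{gather}
\end{proposition}

Multiplying $f$ and $g$ by a constant, we may assume $|M_{12}|=1$. The reflection $t\mapsto-t$ preserves \eqref{e:supp} and the diagonal of $M$, and reverses the sign of $M_{12}$. We thus have two blocks $(f^\pm,g^\pm,W^\pm)$, with matrices
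\[
M^\pm=\begin{pmatrix}M_{11}&\pm1\\ \pm1&M_{22}\end{pmatrix}.
\]
The argument now proceeds in four steps.

\medskip
\textbf{Step 1. Superposition of blocks.}
Take $\delta=\frac1{16(n+1)}$ and $c_l=4l\delta$ for $l=1,\dots,n$. The intervals $I_l=[c_l-\delta,c_l+\delta]$ are pairwise disjoint and lie in $[3\delta,\frac14-3\delta]$. Choose a smooth $1$-periodic function $\psi$, supported in $[-\delta,\delta]+\Z$, with $\int_0^1(\psi')^2=1$. Then $(\psi')^2=1+\Psi'$ for a periodic function $\Psi$.

Let $A$ be a symmetric $n\times n$ matrix with $|A-\Id|<\sigma_0$. If $\sigma_0=\sigma_0(n)$ is small, the numbers
\[
a_j=A_{jj}-M_{11}\sum_{l>j}|A_{jl}|-M_{22}\sum_{l<j}|A_{jl}|
\]
are positive. For $j<l$, choose the sign $\pm$ so that $A_{jl}=\pm|A_{jl}|$, and define functions of $y\in\T^n$ by
\begin{align*}
v_{jl}(y)&=|A_{jl}|^{1/2}f^\pm(y_j-c_l,\,y_l-c_j),\\
v_{lj}(y)&=|A_{jl}|^{1/2}g^\pm(y_j-c_l,\,y_l-c_j),\\
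w_{jl}(y)&=|A_{jl}|\,\big(W_1^\pm e_j+W_2^\pm e_l\big)(y_j-c_l,\,y_l-c_j).
\end{align*}
For the diagonal terms put $v_{jj}(y)=a_j^{1/2}\psi(y_j-c_j)$ and $w_{jj}(y)=a_j\Psi(y_j-c_j)e_j$. By \eqref{e:block},
\begin{align*}
\nabla v_{jl}\otimes\nabla v_{jl}+\nabla v_{lj}\otimes\nabla v_{lj}
&=|A_{jl}|\big(M_{11}e_j\otimes e_j+M_{22}e_l\otimes e_l\big)+A_{jl}\,e_j\odot e_l+\sym\nabla w_{jl}
\end{align*}
for $j<l$, while $\nabla v_{jj}\otimes\nabla v_{jj}=a_je_j\otimes e_j+\sym\nabla w_{jj}$. Now set
\[
v^j=\sum_{l=1}^nv_{jl},\qquad v=(v^1,\dots,v^n),\qquad w=\sum_{j\leq l}w_{jl}.
\]
By \eqref{e:supp}, for all $j$ and $l$ the function $v_{jl}$ is supported in $\{y_j\in I_l+\Z\}$. The summands of $v^j$ therefore have disjoint supports, and no cross terms appear in $\nabla v^j\otimes\nabla v^j$. Adding the identities above, we obtain
\begin{equation}\label{e:near}
(\nabla v)^T\nabla v=A+\sym\nabla w\quad\text{on }\T^n .
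\end{equation}
Moreover, with $C$ depending only on $n$,
\begin{equation}\label{e:nearbounds}
\|v\|_1+\|w\|_1\leq C,\qquad\operatorname{supp}v^j\subset\{y_j\in[3\delta,\tfrac14-3\delta]+\Z\}.
\end{equation}

\medskip
\textbf{Step 2. Embedding of nearly cubical tori.}
Let $A,v,w$ be as in Step 1 and let $r>0$. Define
\[
L=(\Id+rA)^{1/2},\qquad z=\tfrac r2(L+\Id)^{-1}w,\qquad X(y)=Ly+z(y),\qquad F(y)=y-z(y).
\]
Since $L$ is symmetric,
\[
|dX|^2-|dF|^2=|L\,dy|^2-|dy|^2+2\,(L+\Id)dy\cdot dz=rA+r\,dy\cdot dw .
\]
Together with \eqref{e:near} this gives the exact identity
\begin{equation}\label{e:exact}
|dX|^2=|dF|^2+r|dv|^2 .
\end{equation}
By \eqref{e:nearbounds} we have $\|z\|_1\leq Cr$. So for small $r$ the map $X$ induces a diffeomorphism $\T^n\to\R^n/L\Z^n$, and $\|z\|_0<\delta$.

Fix a smooth simple closed curve $\gamma:\R/\Z\to\R^2$, parametrised by arc length, with $\gamma(\sigma)=(\sigma,0)$ for $0\leq\sigma\leq\frac14$. Define $u=(u^1,\dots,u^n):\T^n\to(\R^2)^n$ by
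\[
u^j=\gamma(F_j)+\big(0,\sqrt r\,v^j\big).
\]
This is well defined because $F(y+\xi)=F(y)+\xi$ for $\xi\in\Z^n$. In a neighbourhood of $\operatorname{supp}v^j$ we have $F_j\in(0,\frac14)+\Z$, by \eqref{e:nearbounds}, so there $du^j=(dF_j,\sqrt r\,dv^j)$. Outside $\operatorname{supp}v^j$ we have $du^j=\gamma'(F_j)\,dF_j$ and $dv^j=0$. In both cases
\[
|du^j|^2=(dF_j)^2+r\,(dv^j)^2 ,
\]
and \eqref{e:exact} yields $|du|^2=|dX|^2$.

Furthermore, $u$ lies within $C\sqrt r$, in the $C^1$ norm, of the embedding $y\mapsto(\gamma(y_1),\dots,\gamma(y_n))$. Fix $r=r(n)$ so small that all of the above holds and $u$ is an embedding, for every $A$ with $|A-\Id|<\sigma_0$. Then $u\circ X^{-1}$ is an isometric embedding of $\R^n/L\Z^n$, which is the torus $\T^n$ with the constant metric $\Id+rA$. These metrics fill a neighbourhood of $(1+r)\Id$. After rescaling we have proved the following.

\smallskip
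\emph{There are $\sigma_2,C>0$, depending only on $n$, such that for every constant metric $G$ with $|G-\Id|<\sigma_2$ the torus $(\T^n,G)$ has a smooth isometric embedding into $\R^{2n}$ with image of diameter at most $C$.}

\medskip
\textbf{Step 3. Arbitrary lattices.}
Let $A$ be any constant metric on $\R^n/\Lambda$, and fix a basis $\xi_1,\dots,\xi_n$ of $\Lambda^*$. Apply Lemma \ref{l:lattice} with $N$ so large that $|N^2G_N-\Id|<\sigma_2$. Step 2 and a dilation by $1/N$ give an isometric embedding $u_N$ of $(\T^n,G_N)$ into $\R^{2n}$, with image of diameter at most $C/N$. The cyclic covering $\pi:(\R^n/\Lambda,A)\to(\T^n,G_N)$ is a local isometry. Hence $u_N\circ\pi$ is an isometric immersion with the properties stated in Theorem \ref{t:main}.

To obtain an embedding, choose $\varrho>0$ so small that $A'=A-(2\pi\varrho)^2\,\xi_1\otimes\xi_1$ is positive definite. Carry out the preceding construction for $A'$, with the same basis of $\Lambda^*$. The map
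\[
\big(u_N\circ\pi,\ \varrho\cos2\pi\xi_1,\ \varrho\sin2\pi\xi_1\big):\R^n/\Lambda\to\R^{2n+2}
\]
induces the metric $A$. It is injective because $u_N$ and $(\pi,\xi_1)$ are injective. This proves Theorem \ref{t:main}.

\medskip
\textbf{Step 4. The Monge--Amp\`ere system.}
Given $\Lambda$ and $A$, apply Lemma \ref{l:lattice} with $N$ large, and let $(v,w)$ be the solution from Step 1 for the matrix $N^2G_N$. The maps
\[
\tilde v=N^{-1}v\circ\ell,\qquad\tilde w=N^{-2}\ell^T(w\circ\ell)
\]
are $\Lambda$-periodic and have supremum norm at most $C/N$. They satisfy
\[
(\nabla\tilde v)^T\nabla\tilde v=\ell^TG_N\ell+\sym\nabla\tilde w=A+\sym\nabla\tilde w .
\]
This solves \eqref{e:MA} for $k=n$, and for $k>n$ we add zero components.

Conversely, let $(v,w)$ be a smooth solution of \eqref{e:MA}. After a linear change of variables we may assume $A=4\,\Id$. Put $X=2y+\frac14w$ and $F=-\frac14w$. Then
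\[
|dX|^2=|dF|^2+|dv|^2,\qquad\sym\nabla X=\Id+\tfrac14(\nabla v)^T\nabla v\geq\Id .
\]
So $X$ is a local diffeomorphism, $|dX|^2$ is a flat Riemannian metric on $\R^n/\Lambda$, and $(F,v)$ immerses this metric isometrically in $\R^{n+k}$. Tompkins' theorem gives $k\geq n$. This proves Theorem \ref{t:MA}.\qed

\section{Proof of Proposition \ref{p:block}}\label{s:block}

Fix $R\geq\max\{3,1/\delta\}$. We work with functions of period $2R$ in $s$ and $t$, described on the square $\Omega=[-R,R]^2$, and regard elements of $C^\infty_Q$ as such functions. It is enough to find smooth periodic $f$ and $g$, supported in $\{|s|\leq2\}$ and $\{|t|\leq2\}$ respectively, such that
\begin{equation}\label{e:goal}
\cK(\nabla f\otimes\nabla f+\nabla g\otimes\nabla g)=0,\qquad
\int_\Omega(\partial_sf\,\partial_tf+\partial_sg\,\partial_tg)\neq0 .
\end{equation}
Indeed, rescaling both variables by $2R$ preserves \eqref{e:goal} and gives \eqref{e:supp}. Lemma \ref{l:kernel} then gives \eqref{e:block} with $M_{12}\neq0$.

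Choose $\varphi\in C_c^\infty(-2,2)$ with $\varphi(s)=s^2/2$ on $[-1,1]$, and put
\[
f_0(s,t)=\varphi(s),\qquad g_0(s,t)=\varphi(t).
\]
This pair satisfies the first condition in \eqref{e:goal}, but not the second. We perturb it in three steps.

\medskip
\textbf{Step 1. Tilting the rulings.}
Let $\zeta=-b'$, so that
\[
\int\zeta\,dp=0,\qquad\int p\,\zeta\,dp=1 .
\]
Let $\rho$ be a $2R$-periodic function with $\rho'=1-2Rb$ on $[-R,R]$. It exists because the right-hand side has mean zero. For small $|\theta|$ the equation
\[
s=p+\theta\rho(t)\zeta'(p)
\]
defines $p$ as a smooth function of $(\theta,s,t)$. It is increasing in $s$, and $p=s$ for $|s|\geq\frac12$. Define
\[
f_\theta(s,t)=
\begin{cases}
ps-\tfrac12p^2-\theta\rho(t)\zeta(p),&|s|\leq1,\\
\varphi(s),&\tfrac12\leq|s|\leq R .
\end{cases}
\]
The two formulas agree where both apply, and for $\theta=0$ they give the function $f_0$ above. For $|s|\leq1$ we compute
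\[
\partial_sf_\theta=p,\qquad\partial_tf_\theta=-\theta\rho'(t)\zeta(p).
\]
It follows that
\begin{equation}\label{e:curv}
\det\nabla^2f_\theta=\theta k_\theta,\qquad k_\theta=-\rho''(t)\,\zeta(p)\,\partial_sp ,
\end{equation}
on all of $\Omega$, and $k_\theta$ is supported in $[-\frac12,\frac12]^2$. Taking $p$ as the variable of integration, we also find
\begin{equation}\label{e:meanzero}
\int_\Omega\partial_sf_\theta\,\partial_tf_\theta
=-\theta\int_{-R}^R\!\int\rho'(t)\,p\,\zeta(p)\big(1+\theta\rho(t)\zeta''(p)\big)\,dp\,dt=0 ,
\end{equation}
because $\rho'$ and $\rho\rho'$ have mean zero.

Next we write $k_\theta$ as the image under $\cK$ of a field supported in $Q$. For every $t$,
\[
\int k_\theta\,ds=-\rho''\int\zeta\,dp=0,\qquad
\int s\,k_\theta\,ds=-\rho''\int(p+\theta\rho\zeta')\zeta\,dp=-\rho'' .
\]
The function $b'(s)\rho''(t)$ has the same two moments in $s$. Therefore
\[
h_\theta(s,t)=2\int_{-1}^s(s-s')\big(b'(s')\rho''(t)-k_\theta(s',t)\big)\,ds'
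\]
belongs to $C^\infty_Q$. Set
\[
E_\theta=-2R\,b(s)b(t)\,e_1\odot e_2+h_\theta\,e_2\otimes e_2 .
\]
This field lies in $C^\infty_Q(\Sym)$ and is smooth in $(\theta,s,t)$. Since $\rho''=-2Rb'$, it satisfies
\begin{equation}\label{e:E}
\cK(E_\theta)=k_\theta,\qquad\int_Q(E_\theta)_{12}=-2R .
\end{equation}

\medskip
\textbf{Step 2. The nonlinear equation and its linearisation.}
The unknown is
\[
x=(\alpha,\beta,w,\tau)\in\mathcal X:=C^\infty_Q\times C^\infty_Q\times C^\infty_Q(\R^2)\times\R .
\]
For a small parameter $\eps$ we write
\[
\theta=\eps\tau,\qquad f=f_\theta+\eps\alpha,\qquad g=g_0+\eps\beta ,
\]
and we define
\[
\cP(x,\eps)=\nabla f_\theta\odot\nabla\alpha+\nabla g_0\odot\nabla\beta
+\eps\big(\nabla\alpha\otimes\nabla\alpha+\nabla\beta\otimes\nabla\beta\big)+\tau E_\theta+\sym\nabla w .
\]
This is a smooth tame map into $C^\infty_Q(\Sym)$, defined wherever $|\eps\tau|$ is small. By construction,
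\begin{equation}\label{e:epsP}
\eps\cP(x,\eps)=\nabla f\otimes\nabla f+\nabla g\otimes\nabla g-\nabla f_\theta\otimes\nabla f_\theta-\nabla g_0\otimes\nabla g_0+\theta E_\theta+\eps\sym\nabla w .
\end{equation}

We first find a suitable zero of $\cP$ with $\eps=0$. For $\chi\in C^\infty_Q$ let $x_0=(\alpha_0,\beta_0,w_0,0)$, where
\[
\alpha_0=\partial_s^2\chi,\qquad\beta_0=-\partial_t^2\chi,\qquad
w_0=2(\partial_s\chi,-\partial_t\chi)-2\alpha_0\nabla f_0-2\beta_0\nabla g_0 .
\]
On $Q$ we have $\nabla^2f_0=e_1\otimes e_1$ and $\nabla^2g_0=e_2\otimes e_2$, so the last identity in \eqref{e:ident} gives $\cP(x_0,0)=0$. Consider the quadratic functional
\[
J(\alpha,\beta)=\int_Q(\partial_s\alpha\,\partial_t\alpha+\partial_s\beta\,\partial_t\beta).
\]
If $\chi=b(s)b(t)\cos\lambda(s+t)$, then as $\lambda\to\infty$
\[
\lambda^{-6}J(\alpha_0,\beta_0)\to\Big(\int b^2\Big)^2>0 .
\]
We fix $\lambda$ so large that $J(\alpha_0,\beta_0)\neq0$.

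By \eqref{e:ident}, the derivative of $\cP$ with respect to $x$ in the direction $\dot x=(\dot\alpha,\dot\beta,\dot w,\dot\tau)$ is
\begin{equation}\label{e:lin}
\partial_x\cP(x,\eps)\,\dot x=-2\dot\alpha\,\nabla^2f-2\dot\beta\,\nabla^2g
+\sym\nabla\big(\dot w+2\dot\alpha\nabla f+2\dot\beta\nabla g\big)+\dot\tau\,G ,
\end{equation}
where
\[
G=E_\theta+\theta\,\partial_\theta E_\theta+\eps\,\nabla(\partial_\theta f_\theta)\odot\nabla\alpha\in C^\infty_Q(\Sym).
\]
At $(x_0,0)$ we have $G=E_0$, and by \eqref{e:E} we may take $G_0=E_0$ in Proposition \ref{p:diag}. Choose an open neighbourhood $U\subset\mathcal X\times\R$ of $(x_0,0)$ on which $\cP$ is defined, on which
\begin{equation}\label{e:J}
J(\alpha,\beta)\neq0 ,
\end{equation}
and on which \eqref{e:close} holds for $H_1=\nabla^2f|_Q$, $H_2=\nabla^2g|_Q$ and $G$.

Given $(x,\eps)\in U$ and $D\in C^\infty_Q(\Sym)$, let $(\Phi,d_1,d_2,c)$ be provided by Proposition \ref{p:diag}, and set
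\[
\dot\alpha=-\tfrac12d_1,\qquad\dot\beta=-\tfrac12d_2,\qquad
\dot w=-\Phi+d_1\nabla f+d_2\nabla g,\qquad\dot\tau=-c .
\]
Then $\dot x\in\mathcal X$, and \eqref{e:lin} and \eqref{e:diag} give
\[
\partial_x\cP(x,\eps)\,\dot x=d_1H_1+d_2H_2-\sym\nabla\Phi-cG=D .
\]
So $\partial_x\cP$ has a smooth tame family of right inverses on $U$.

\medskip
\textbf{Step 3. Solution and conclusion.}
Consider the map $P(x,\eps)=(\cP(x,\eps),\eps)$ on $U$. A right inverse of its derivative sends $(D,\dot\eps)$ to $(\dot x,\dot\eps)$, where $\dot x$ is obtained from Step 2 with $D-\dot\eps\,\partial_\eps\cP$ in place of $D$. By Theorem \ref{t:NM}, the set $P(U)$ contains a neighbourhood of $P(x_0,0)=(0,0)$. Hence there is $(x,\eps)\in U$ with
\[
\eps\neq0\qquad\text{and}\qquad\cP(x,\eps)=0 .
\]
The corresponding functions $f$ and $g$ are smooth, periodic, and supported in $\{|s|\leq2\}$ and $\{|t|\leq2\}$ respectively.

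Apply $\cK$ to \eqref{e:epsP}. Using \eqref{e:ident}, \eqref{e:curv}, \eqref{e:E} and $\det\nabla^2g_0=0$, we get
\[
\cK(\nabla f\otimes\nabla f+\nabla g\otimes\nabla g)=\theta k_\theta-\theta k_\theta=0 ,
\]
which is the first condition in \eqref{e:goal}. Next integrate the off-diagonal entry of \eqref{e:epsP} over $\Omega$. By \eqref{e:meanzero}, \eqref{e:E} and $\partial_sg_0=0$,
\[
\int_\Omega(\partial_sf\,\partial_tf+\partial_sg\,\partial_tg)=2R\,\theta .
\]

It remains to show that $\theta=\eps\tau\neq0$. Suppose that $\tau=0$. Then $f_\theta=f_0$, and the off-diagonal entry of $\cP(x,\eps)=0$ reads
\[
s\,\partial_t\alpha+t\,\partial_s\beta+\eps\,(\partial_s\alpha\,\partial_t\alpha+\partial_s\beta\,\partial_t\beta)+\tfrac12(\partial_tw_1+\partial_sw_2)=0\quad\text{in }Q .
\]
Integrating over $Q$ gives $\eps J(\alpha,\beta)=0$, which contradicts \eqref{e:J}. Thus the second condition in \eqref{e:goal} holds as well, and Proposition \ref{p:block} is proved.\qed

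\end{document}
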